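\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\lag}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\nm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\bs}{\boldsymbol{\sigma}}

\title{Yang-Baxter maps and superdiffusion\\ in isotropic integrable spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spin transport at infinite temperature is proved to be faster than diffusive and slower than ballistic for the isotropic Heisenberg chain, its $SU(n)$ versions and their integrable Trotterisations, the Hubbard chain, and the classical circuit of Krajnik and Prosen. The time average of the mean-square displacement up to time $T$ lies between constant multiples of $T^{6/5}$ and $T^2/\log T$, and is at least a constant multiple of $T^{3-\sqrt3}$ along a sequence of times. Thus the spin diffusion constant is infinite and the spin Drude weight is zero. The classical gate is a real form of the Yang-Baxter map generated by the simplest classical star-triangle relation. It obeys a bilocal conservation law, which holds in the same form for the quantum models and yields a closed inequality for the current correlations. No use is made of the Bethe ansatz or of hydrodynamic assumptions. The conjectured exponent $4/3$ is not reached.
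\end{abstract}

\section{Introduction}

The star-triangle relation is one of the basic forms of the Yang-Baxter equation for lattice models of statistical mechanics \cite{Baxter}. Following work of Bazhanov and Sergeev \cite{BS}, Kels \cite{Kels} showed how to turn its classical solutions into Yang-Baxter maps in the sense of \cite{Veselov}. Four edge functions are added around a square, and the sum is read as the generating function of a map. The gate of model (I) below is a real form of one such map. This paper concerns a question of a different kind, namely how fast spin spreads under an integrable dynamics.

Consider a chain at infinite temperature, let $M^3_x$ be a component of the spin in the unit cell $x$, and define
\begin{equation}\label{Vdef}
V(t)=\sum_{x\in\mathbb{Z}}x^2\av{M^3_x(t)\,M^3_0}.
\end{equation}
Diffusion corresponds to $V(t)\sim t$, and ballistic transport to $V(t)\sim t^2$. For the isotropic Heisenberg chain it is conjectured that neither occurs, and that $V(t)\sim t^{4/3}$. This rests on numerical work \cite{Znidaric,LZP}, kinetic theory \cite{GV} and experiments \cite{Scheie,Wei}. The same behaviour is expected for the classical circuit of \cite{KP}, the Hubbard chain \cite{Fava}, and other integrable models with non-abelian symmetry \cite{Superuniv}. A review is given in \cite{BGI}.

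Much less has been proved. The closest result to this paper is due to Prosen \cite{Prosen}, who used a bilocal, almost conserved operator to bound the diffusion constants of the Heisenberg and Hubbard chains from below by a positive number. Further lower bounds were developed in \cite{MKP,Doyon}. Divergence of the diffusion constant was derived in \cite{IDMP} using the thermodynamic Bethe ansatz and generalised hydrodynamics, and the absence of ballistic transport was argued in \cite{CP} from the string description of Bethe states. To our knowledge, neither statement has been proved without assumptions of this kind.

Both statements are proved here, for the following models. Below, $P$ is the permutation of two copies of $\mathbb{C}^n$, where $n\geq2$.
\begin{enumerate}
\item[(I)] The classical brickwork circuit of unit spins with the gate \eqref{gate}, for any real $\kappa\neq0$. This is the model of \cite{KP}.
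\item[(II)] The quantum brickwork circuit with the gate $e^{-\ii\psi P}$, where $\sin2\psi\neq0$. For $n=2$ this is the model of \cite{VZP}.
\item[(III)] The chain with Hamiltonian $\sum_xP_{x,x+1}$. For $n=2$ this is the spin-$\frac12$ Heisenberg chain.
\item[(IV)] The Hubbard chain with any coupling $U\neq0$.
\end{enumerate}
Let $\overline V(T)$ denote the average of $V(t)$ over $0<t\leq T$, where $t$ is an integer for the circuits.

\begin{theorem}\label{thm:main}
For each of the models (I)--(IV) there are constants $c,C>0$ such that, for all integers $T\geq2$,
\begin{equation}\label{mainbounds}
\overline V(T)\geq c\,T^{6/5},\qquad V(T)\leq \frac{C\,T^2}{\log T}.
\end{equation}
Furthermore,
\begin{equation}\label{mainlimsup}
\limsup_{T\to\infty}\frac{\overline V(T)}{T^{3-\sqrt3}}>0 .
\end{equation}
\end{theorem}

In particular, if $V(t)$ grows like $t^{2/z}$, then $z\leq1+1/\sqrt3\approx1.577$. The conjectured value is $z=3/2$, while diffusion has $z=2$.

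A single gate obeys two conservation laws, which for model (I) can be read off from the generating function of \cite{Kels}. One is conservation of spin. The other leads to a bilocal charge, known in the quantum models as the level-one Yangian generator \cite{Bernard,UK}, which is the operator used in \cite{Prosen}. The new ingredient is the way this charge is used. If it is cut off at distance $\ell$, its time derivative is the product of a spin and a spin current which are a distance of order $\ell$ apart. If transport is slow, this current is itself nearly a time derivative. The cut-off charge can then be corrected so that it survives for much longer than time $\ell$, which forces transport to be fast. The upper bound comes from multiplying the same charge by the total spin. Variational formulas are used in the manner of the work of Landim, Quastel, Salmhofer and Yau on the exclusion process \cite{LQSY}.

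Section \ref{sec:map} derives the two conservation laws from the generating function. Section \ref{sec:bounds} proves the bounds for any chain which has such laws. Section \ref{sec:models} verifies the hypotheses for the four models, which completes the proof of Theorem \ref{thm:main}.

\section{Star-triangle relation and conservation laws}\label{sec:map}

\subsection{The Yang-Baxter map}

The edge function $\lag_\alpha(y,w)=\alpha\Log(y-w)$ solves the classical star-triangle relation. That is, the value of
$\lag_{-\alpha}(y_0,y_1)+\lag_{\alpha+\beta}(y_0,y_2)+\lag_{-\beta}(y_0,y_3)$
at its critical point in $y_0$ differs from
$\lag_{\alpha}(y_2,y_3)+\lag_{-\alpha-\beta}(y_1,y_3)+\lag_{\beta}(y_1,y_2)$
by a locally constant function of $y_1,y_2,y_3$. Following \cite{Kels}, form the sum
\begin{equation}
\mathcal R=\lag_{\alpha_+-\beta_-}(y_1,y_2)-\lag_{\alpha_--\beta_-}(y_1,y_2')
-\lag_{\alpha_+-\beta_+}(y_1',y_2)+\lag_{\alpha_--\beta_+}(y_1',y_2'),
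\end{equation}
and set
\begin{equation}\label{genfun}
z_k=\frac{\partial\mathcal R}{\partial y_k},\qquad z_k'=-\frac{\partial\mathcal R}{\partial y_k'},\qquad k=1,2.
\end{equation}
These equations define a birational Yang-Baxter map $(y_1,z_1,y_2,z_2)\mapsto(y_1',z_1',y_2',z_2')$ \cite{Kels}.

Let $v(y)$ be the column vector $(y,1)^{\mathsf T}$. The matrix
\begin{equation}
L_\alpha(y,z)=\alpha_-+v(y)\bigl[(\alpha_+-\alpha_-)\,(0,1)+z\,(1,-y)\bigr]
\end{equation}
has eigenvalues $\alpha_\pm$, and $v(y)$ is an eigenvector for $\alpha_+$. Put $A=L_\alpha(y_1,z_1)$ and $B=L_\beta(y_2,z_2)$, and define $A',B'$ in the same way from the primed variables. The following is a Lax representation of the familiar type \cite{SV,KP}, here read off from the four edges of $\mathcal R$.

\begin{prop}\label{prop:lax}
The equations \eqref{genfun} imply $A+B=A'+B'$ and $AB=B'A'$.
\end{prop}

\begin{proof}
The projector with image $v(y)$ and kernel $v(w)$ is
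\[
\pi(y,w)=v(y)\Bigl[(0,1)+\frac{(1,-y)}{y-w}\Bigr].
\]
Each derivative in \eqref{genfun} has one term for each of the two edges at the vertex. Therefore
\begin{equation}
\begin{split}
A&=\alpha_-+(\alpha_+-\beta_-)\pi(y_1,y_2)-(\alpha_--\beta_-)\pi(y_1,y_2'),\\
B&=\beta_-+(\alpha_+-\beta_-)\pi(y_2,y_1)-(\alpha_+-\beta_+)\pi(y_2,y_1'),\\
A'&=\alpha_-+(\alpha_+-\beta_+)\pi(y_1',y_2)-(\alpha_--\beta_+)\pi(y_1',y_2'),\\
B'&=\beta_-+(\alpha_--\beta_-)\pi(y_2',y_1)-(\alpha_--\beta_+)\pi(y_2',y_1').
\end{split}
\end{equation}
The first identity follows from $\pi(y,w)+\pi(w,y)=1$. The same formulas give
\[
(\alpha_+-B)v(y_1')\in\mathbb{C}v(y_1),\qquad(\beta_+-A')v(y_2)\in\mathbb{C}v(y_2').
\]
Hence $(\lambda-A)(\lambda-B)$ and $(\lambda-B')(\lambda-A')$ both annihilate $v(y_1')$ at $\lambda=\alpha_+$, and both annihilate $v(y_2)$ at $\lambda=\beta_+$. Their difference is the constant matrix $AB-B'A'$. It annihilates two independent vectors, so it is zero.
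\end{proof}

\subsection{Real spins}

Take $\alpha_\pm=\pm\ii$ and $\beta_\pm=\kappa\pm\ii$, with $\kappa$ real and nonzero. In terms of the Pauli matrices $\bs$, write
\[
A=\ii\,a\cdot\bs,\qquad B=\kappa+\ii\,b\cdot\bs,\qquad B'=\kappa+\ii\,a'\cdot\bs,\qquad A'=\ii\,b'\cdot\bs .
\]
Here $(a,b)$ are the left and right spins before the two lines cross, and $(a',b')$ are the left and right spins afterwards.

\begin{prop}\label{prop:gate}
The map $(a,b)\mapsto(a',b')$ is given by
\begin{equation}\label{gate}
a'\cdot\bs=K^{-1}(b\cdot\bs)K,\qquad b'\cdot\bs=K^{-1}(a\cdot\bs)K,\qquad K=\kappa+\ii(a+b)\cdot\bs .
\end{equation}
It restricts to a diffeomorphism of $S^2\times S^2$ which commutes with rotations, preserves the uniform measure, and satisfies
\begin{equation}\label{twolaws}
a'+b'=a+b,\qquad a'\times b'-a\times b=\kappa(b'-a).
\end{equation}
\end{prop}

\begin{proof}
The relations \eqref{twolaws} are the traceless parts of the identities in Proposition \ref{prop:lax}. Since $K=A+B=A'+B'$ and $A^2=A'^2=-1$, the identity $AB=B'A'$ reads $AK+1=KA'+1$. This gives \eqref{gate}.

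For real spins $K$ is a nonzero multiple of an element of $SU(2)$. The map therefore exchanges the two spins and rotates them about $a+b$, through an angle which depends only on $|a+b|$. Conditionally on $a+b$, the uniform measure is invariant under both operations.
\end{proof}

Up to the normalisation of $\kappa$, the map \eqref{gate} is the gate of \cite{KP}. It is the second relation in \eqref{twolaws} that will control transport.

\section{From conservation laws to transport}\label{sec:bounds}

\subsection{Setting and general theorem}

Each cell $x\in\mathbb{Z}$ carries a copy of the same algebra. This is either a matrix algebra with its normalised trace, or the continuous functions on a compact probability space. An observable will mean one that depends on finitely many cells. The product state is $\av{\cdot}$, and $\|A\|=\av{A^*A}^{1/2}$. The translation to the right is $\tau$, and $A_x=\tau^xA$. The notation $A\equiv B$ means that $A-B=\tau E-E$ for some observable $E$. The extensive inner product and seminorm are
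\begin{equation}
\ip{A}{B}=\sum_{x}\bigl(\av{A^*B_x}-\av{A^*}\av{B}\bigr),\qquad\nm{A}=\ip{A}{A}^{1/2}.
\end{equation}
They are unchanged when $A$ is replaced by an equivalent observable.

Two types of dynamics are allowed.
\begin{itemize}
\item \emph{Discrete time.} One step is a state-preserving $*$-automorphism $\Phi$ commuting with $\tau$, and $\Phi^{\pm1}$ enlarge supports by at most one cell on each side. Put $\delta=\Phi-1$ and $\theta=\Phi$.
\item \emph{Continuous time} (matrix algebras only). The Hamiltonian is $\sum_xh_x$, where $h$ is self-adjoint and supported on the cells $0,1$. Put $\delta=\ii[\sum_xh_x,\,\cdot\,]$ and $\theta=1$.
\end{itemize}
In both cases
\begin{equation}\label{leibniz}
\delta(AB)=(\delta A)B+(\theta A)\,\delta B .
\end{equation}
Upper indices will denote components. For a fixed real antisymmetric matrix $\Omega\neq0$, write $A\wedge B=\sum_{\mu,\nu}\Omega_{\mu\nu}A^\mu B^\nu$. The hypotheses are as follows.

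\begin{enumerate}
\item[(A)] There are nonzero self-adjoint observables $M^\mu$ on the cell $0$, and self-adjoint observables $j^\mu$ on the cells $0,1$, with
\[
\delta M_x=j_{x-1}-j_x,\qquad\ip{M^\mu}{j^\nu}=0 .
\]
A group acts cell by cell through state-preserving automorphisms which commute with the dynamics and with $\tau$. The vectors $M$ and $j$ transform in the same orthogonal representation, which is irreducible over $\mathbb{C}$.
\item[(B)] There is an observable $q$ with $\delta q\equiv j_0\wedge M_1-\theta M_0\wedge j_0$.
\item[(C)] The number $\gamma=\ip{j^3}{q+M_0\wedge M_1}$ is nonzero.
\end{enumerate}
By Schur's lemma, $\av{M^\mu}=\av{j^\mu}=0$ and $\av{M^\mu M^\nu}=\chi\delta_{\mu\nu}$ with $\chi>0$. It may be assumed that $\av q=0$.

\begin{theorem}\label{thm:general}
If (A), (B) and (C) hold, then \eqref{mainbounds} and \eqref{mainlimsup} hold.
\end{theorem}

From now on, $c$ and $C$ denote positive constants which depend only on the model.

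Hypothesis (B) is a bilocal conservation law. For an interval $I$ put
\begin{equation}
M_I=\sum_{x\in I}M_x,\qquad Q_I=\sum_{x\in I}q_x+\sum_{\substack{x,y\in I\\x<y}}M_x\wedge M_y .
\end{equation}
By (B) there is an observable $e$ with $\delta q_x=j_{x-1}\wedge M_x-\theta M_x\wedge j_x+e_{x-1}-e_x$. Adding one cell at a time and using \eqref{leibniz} gives, for $I=[r,s]$,
\begin{equation}\label{bilocal}
\delta Q_I=j_{r-1}\wedge M_I-\theta M_I\wedge j_s+e_{r-1}-e_s .
\end{equation}

\subsection{Extensive observables}

Let $E_x$ be the conditional expectation onto the cells $\leq x$, and let $D_x=E_x-E_{x-1}$. The $D_x$ are mutually orthogonal projections, as in Gordin's martingale method \cite{Gordin}. If $\av A=0$, then $A=\sum_xD_xA$ is a finite sum. The observable
\begin{equation}
A^\sharp=\sum_x\tau^{-x}D_xA
\end{equation}
satisfies $A^\sharp\equiv A$ and $D_0A^\sharp=A^\sharp$. Its translates are orthogonal, so $\nm A=\|A^\sharp\|$. In particular, for any observable $A$,
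\begin{equation}\label{crude}
\nm A\leq\sqrt n\,\|A\|\qquad\text{if at most $n$ of the $D_xA$ are nonzero.}
\end{equation}
This applies when $A$ is supported on $n$ consecutive cells. All of these statements have mirror images, with left and right exchanged.

\begin{lemma}\label{lem:prod}
(i) Let $B$ have mean zero and be supported on an interval of $n$ cells, and let $A$ be supported on one side of that interval. Then $\nm{AB}\leq\sqrt n\,\|A\|\,\|B\|$.

(ii) Let $B$ be a product of mean-zero observables with disjoint supports. If no translate of the support of $Z$ meets all of these supports, then $\ip ZB=0$.
\end{lemma}

\begin{proof}
For (i), suppose that $A$ is on the left. Then $D_x(AB)=0$ for $x$ outside the interval, and $\|AB\|=\|A\|\,\|B\|$, so \eqref{crude} applies. The other case is the mirror image. For (ii), every term of $\ip ZB$ has an independent factor of mean zero.
\end{proof}

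Let $\mathcal H$ be the Hilbert space obtained from $\nm\cdot$. In discrete time $\Phi$ is unitary on $\mathcal H$. In continuous time, the Lieb-Robinson bound \cite{LR} shows that $A(t)$ is approximated by local observables with exponentially small error, uniformly for bounded $t$. The dynamics therefore defines a strongly continuous unitary group on $\mathcal H$, whose generator extends $\delta$. For an observable $A$, the commutator $\delta^nA$ is supported on $O(n)$ cells and has norm at most $C_A^n\,n!$. So observables are analytic vectors, and by Nelson's theorem \cite{Nelson} they form a core.

In the spectral representation $\delta$ is multiplication by $\delta(\omega)$, where $\delta(\omega)=e^{\ii\omega}-1$ with $|\omega|\leq\pi$ in discrete time, and $\delta(\omega)=\ii\omega$ in continuous time. By Schur's lemma, every combination $\sum_\mu\xi_\mu j^\mu$ with a real unit vector $\xi$ has the same spectral measure $\rho$. Define
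\begin{equation}\label{Fdef}
F(T)=\int\frac{d\rho(\omega)}{T^{-2}+|\delta(\omega)|^2},\qquad T\geq1 .
\end{equation}
This function is nondecreasing. Since $\rho\neq0$ by (C), it satisfies $c\leq F(T)\leq CT^2$.

\begin{lemma}\label{lem:var}
For integers $T\geq1$, one has $cF(T)\leq\overline V(T)\leq CF(T)$ and $V(T)\leq CF(T)$. If $j^\xi=\sum_\mu\xi_\mu j^\mu$ with $|\xi|=1$, then for every observable $Z$,
\begin{equation}\label{varlow}
|\ip{j^\xi}{Z}|^2\leq F(T)\bigl(T^{-2}\nm Z^2+\nm{\delta Z}^2\bigr).
\end{equation}
With the infimum taken over observables $g$,
\begin{equation}\label{varup}
F(T)=\inf_g\bigl(\nm g^2+T^2\nm{j^\xi-\delta g}^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal J_x$ be the integral, or sum, of $j^3_x(s)$ over $0\leq s<t$. Then $M^3_x(t)-M^3_x=\mathcal J_{x-1}-\mathcal J_x$. Take the correlation of each side with its value at $x=0$, multiply by $x^2$, and sum over $x$. The result is $-2V(t)=-2\nm{\mathcal J_0}^2$, so that
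\[
V(t)=\int\frac{|e^{\ii\omega t}-1|^2}{|\delta(\omega)|^2}\,d\rho(\omega),
\]
where the integrand equals $t^2$ at $\omega=0$. Now $|\delta(\omega)|$ is comparable to $|\omega|$. The average of $|e^{\ii\omega t}-1|^2$ over $0<t\leq T$ is comparable to $\min(1,\omega^2T^2)$, and its value at $t=T$ is at most a constant times this. The first statements follow.

The bound \eqref{varlow} is the Cauchy-Schwarz inequality in the spectral representation. For \eqref{varup}, the minimum of $|u|^2+T^2|1-\delta(\omega)u|^2$ over $u\in\mathbb{C}$ is the integrand of \eqref{Fdef}, and observables are dense in the graph norm of $\delta$.
\end{proof}

\subsection{Lower bound}

Fix an integer $\ell\geq4$ and let $\varphi(n)=\ell^{-2}\max(\ell-|n-2\ell|,0)$. This is supported on $\ell<n<3\ell$, and
\begin{equation}\label{phi}
\sum_n\varphi(n)=1,\qquad\sum_n\varphi(n)^2\leq\ell^{-1},\qquad\sum_n|\varphi(n+1)-\varphi(n)|^2=2\ell^{-3}.
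\end{equation}
Define the smeared currents
\[
J=\sum_n\varphi(n)\,j_{-n-1},\qquad\tilde J=\sum_n\varphi(n)\,j_n .
\]
The next lemma says that they are close to time derivatives, with an error controlled by $F$ itself. It is essential that the new observables stay away from the origin.

\begin{lemma}\label{lem:corr}
For each $\mu$ there is a mean-zero observable $G^\mu$, supported on cells $\leq-\ell$, with
\begin{equation}\label{corr}
\|G^\mu\|^2\leq\frac{CF(\ell)}{\ell},\qquad\|\tau G^\mu-G^\mu\|^2+\|J^\mu-\delta G^\mu\|^2\leq\frac{CF(\ell)}{\ell^3}.
\end{equation}
There is also a mean-zero $\tilde G^\mu$, supported on cells $\geq\ell$, which satisfies the same bounds with $\tilde J$ in place of $J$.
\end{lemma}

\begin{proof}
The index $\mu$ is omitted. By \eqref{varup} there is a mean-zero $g$ with
\[
\nm g^2+\ell^2\nm{j-\delta g}^2\leq2F(\ell).
\]
Replacing $g$ by $g^\sharp$, it may be assumed that $g=D_0g$. Put $G=\sum_n\varphi(n)\tau^{-n}g$. The translates of $g$ are orthogonal, so \eqref{phi} gives the bounds on $G$ and $\tau G-G$.

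Next it will be shown that
\begin{equation}\label{speed}
D_k\delta g=0\quad(|k|\geq2),\qquad\|D_{\pm1}\delta g\|\leq C\|g\| .
\end{equation}
The observable $\delta g$ is supported on cells $\leq1$. The adjoint of $\delta$ with respect to $\av{A^*B}$ is $\Phi^{-1}-1$ or $-\delta$. It sends observables on cells $\leq-2$ to observables on cells $\leq-1$, and these are orthogonal to $g$. This proves the first claim. In discrete time the second holds because $\Phi$ is an isometry. In continuous time, write
\[
\delta g=\ii[h_{-1}+h_0,g]+\ii\Bigl[\sum_{x\leq-2}h_x,\,g\Bigr].
\]
The first term has norm at most $C\|g\|$. The second is supported on cells $\leq0$ and is annihilated by $E_{-1}$, so it lies in the range of $D_0$. This proves \eqref{speed}.

Now let $A=j_{-1}-\delta g$. Then $A=D_{-1}A+D_0A+D_1A$, and
\[
J-\delta G=\sum_n\varphi(n)\tau^{-n}A^\sharp+\sum_{k=\pm1}\sum_n\bigl(\varphi(n)-\varphi(n-k)\bigr)\tau^{-n}D_kA .
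\]
Each sum over $n$ is orthogonal. Since $\|A^\sharp\|=\nm{j-\delta g}$, it follows from \eqref{phi} and \eqref{speed} that
\[
\|J-\delta G\|\leq\ell^{-1/2}\nm{j-\delta g}+C\ell^{-3/2}(1+\|g\|)\leq C\ell^{-3/2}F(\ell)^{1/2}.
\]
The construction of $\tilde G$ is the mirror image, with $j_0$ in place of $j_{-1}$.
\end{proof}

\begin{prop}\label{prop:closed}
For all $T\geq1$ and all integers $\ell\geq4$,
\begin{equation}\label{closed}
F(T)\left(\frac{\ell}{T^2}+\frac{F(\ell)}{\ell^3}\right)\geq c .
\end{equation}
\end{prop}

\begin{proof}
Cut off the bilocal charge by setting
\[
Z_0=\sum_n\varphi(n)\bigl(Q_{[0,n]}-Q_{[1,n]}\bigr)=q_0+\sum_n\varphi(n)\,M_0\wedge M_{[1,n]} .
\]
By \eqref{bilocal}, $\delta(Q_{[0,n]}-Q_{[1,n]})\equiv j_0\wedge M_{n+1}-\theta M_0\wedge j_n$. Therefore
\begin{equation}
\delta Z_0\equiv J\wedge M_0-\theta M_0\wedge\tilde J .
\end{equation}
The test observable for \eqref{varlow} will be
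\begin{equation}
Z=Z_0-G\wedge M_0+M_0\wedge\tilde G .
\end{equation}
From \eqref{leibniz} and $\delta M_0=j_{-1}-j_0$,
\begin{equation}\label{deltaZ}
\begin{split}
\delta Z\equiv{}&(J-\delta G)\wedge M_0-\theta(\tau G-G)\wedge j_0\\
&-\theta M_0\wedge(\tilde J-\delta\tilde G)+j_0\wedge(\tau\tilde G-\tilde G).
\end{split}
\end{equation}
In each term, one factor has mean zero and is supported on $[-1,1]$. The other factor is supported on one side of this interval. Lemmas \ref{lem:prod}(i) and \ref{lem:corr} give
\[
\nm{\delta Z}^2\leq\frac{CF(\ell)}{\ell^3}.
\]
The same lemmas, with $\|M^\mu_{[1,n]}\|^2=n\chi$ and $F(\ell)\leq C\ell^2$, give $\nm Z^2\leq C\ell$.

The current $j^3$ is supported on two adjacent cells. By Lemma \ref{lem:prod}(ii) it is orthogonal in $\mathcal H$ to $G\wedge M_0$, to $M_0\wedge\tilde G$, and to $M_0\wedge M_n$ for $n\geq2$. Hence $\ip{j^3}{Z}=\gamma\neq0$, and \eqref{closed} follows from \eqref{varlow}.
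\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:general}]
By Lemma \ref{lem:var} it is enough to consider $F$, and to take $T$ large. Choose $\ell=\lceil T^{4/5}\rceil$, so that $F(\ell)\leq F(T)$. With $u=T^{-6/5}F(T)$, the inequality \eqref{closed} gives $2u+u^2\geq c$. So $u$ is bounded below.

Next let $p=3-\sqrt3$, which satisfies $(2-p)(4-p)=2$. Suppose that $F(T)=o(T^p)$, and choose $\ell=\lceil T^{2-p}\rceil$. The left-hand side of \eqref{closed} is then
\[
o\bigl(T^{p-2}\ell\bigr)+o\bigl(T^p\ell^{p-3}\bigr)=o(1),
\]
which is a contradiction.
\end{proof}

\begin{remark}
If only the trivial bound $F(\ell)\leq C\ell^2$ is used in \eqref{closed}, the best choice is $\ell=T$, and it gives $F(T)\geq cT$. This is a diffusive bound of the type found in \cite{Prosen}. The improvement comes from the corrections $G$ and $\tilde G$.
\end{remark}

\subsection{Upper bound}

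Let $I=[1,N]$, with $N$ large. Let $\Pi$ be the orthogonal projection of $\mathcal H$ onto the orthogonal complement of the $M^\mu$, and write $X\approx Y$ if $\nm{\Pi(X-Y)}=O(\sqrt N)$. An \emph{end observable} is a product $b=b^L\,\tau^Nb^R$, where $b^L$ and $b^R$ do not depend on $N$.

\begin{lemma}\label{lem:end}
Let $b$ be an end observable, let $u$ be a fixed mean-zero observable, and put $u_I=\sum_{x\in I}u_x$. Then $b\approx0$ and $bu_I\approx u_Ib\approx N\av b\,u$. In particular, $bM^\mu_I\approx0$.
\end{lemma}

\begin{proof}
By \eqref{crude}, any observable of bounded norm on $O(N)$ consecutive cells is $\approx0$. This covers $b$. It also allows $u_I$ to be replaced by the sum $u^\circ$ of those $u_x$ which lie strictly between the supports of $b^L$ and $\tau^Nb^R$. This sum commutes with $b$, and $\|u^\circ\|=O(\sqrt N)$. In
\[
bu^\circ=\av b\,u^\circ+\bigl(b^L-\av{b^L}\bigr)(\tau^Nb^R)\,u^\circ+\av{b^L}\bigl(\tau^Nb^R-\av{b^R}\bigr)u^\circ,
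\]
the last two terms are $\approx0$ by Lemma \ref{lem:prod}(i). Finally, $u^\circ\approx Nu$.
\end{proof}

Fix $\nu$ such that the $\nu$-th column of $\Omega$ is nonzero, and define
\[
Y_N=Q_IM_I^\nu,\qquad\hat\jmath=2\chi\sum_\lambda\Omega_{\lambda\nu}\,j^\lambda .
\]

\begin{prop}\label{prop:cubic}
There are observables $R_N$ such that
\begin{equation}
\delta Y_N\approx N\hat\jmath+R_N,\qquad|\ip{R_N}{R_{N'}}|\leq CN^2\quad(N\leq N').
\end{equation}
\end{prop}

\begin{proof}
By \eqref{leibniz}, $\delta Y_N=(\delta Q_I)M^\nu_I+(\theta Q_I)(j_0^\nu-j_N^\nu)$.

The differences $\theta M^\mu_I-M^\mu_I$, and the commutators of $M_I^\mu$ with end observables, are sums of end observables. By \eqref{bilocal}, $\delta Q_I$ is therefore a sum of a fixed number of terms of the forms $b$ and $bM^\mu_I$. The same is true of $\theta Q_I-Q_I$, which equals $\delta Q_I$ or $0$. Using \eqref{bilocal}, Lemma \ref{lem:end}, and the antisymmetry of $\Omega$,
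\begin{equation}\label{deltaY}
\delta Y_N\approx\sum_{\lambda,\mu}\Omega_{\lambda\mu}\bigl(j_0^\lambda+j_N^\lambda\bigr)M_I^\mu M_I^\nu+Q_I\bigl(j_0^\nu-j_N^\nu\bigr).
\end{equation}
Let $W_I^{\mu\nu}$ be the sum of $M^\mu_xM^\nu_y$ over $x<y$ in $I$. With $u=M^\mu M^\nu-\chi\delta_{\mu\nu}$,
\[
M_I^\mu M_I^\nu=N\chi\delta_{\mu\nu}+W^{\mu\nu}_I+W^{\nu\mu}_I+u_I,\qquad
Q_I=\sum_{\lambda,\mu}\Omega_{\lambda\mu}W_I^{\lambda\mu}+q_I .
\]
Substitute these into \eqref{deltaY}. The terms with $N\chi\delta_{\mu\nu}$ give $N\hat\jmath$. The terms with $u_I$ and $q_I$ are $\approx0$ by Lemma \ref{lem:end}, because $\av j=0$. In the remaining terms, $W_I$ may be replaced by $W_{[2,N-1]}$, since the difference consists of terms $b$ and $bM_I^\mu$. What is left is a fixed linear combination $R_N$ of the observables
\[
j_0^\lambda\,W^{\mu\mu'}_{[2,N-1]},\qquad j_N^\lambda\,W^{\mu\mu'}_{[2,N-1]} .
\]

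The terms $M_x^\mu M_y^{\mu'}$ of $W^{\mu\mu'}$ are orthogonal and have norm $\chi$. Hence $\nm{R_N}\le CN$ by Lemma \ref{lem:prod}(i). Now let $N\leq N'$. The support of $R_N$ has $N+2$ cells. By Lemma \ref{lem:prod}(ii), a term of $R_{N'}$ contributes to $\ip{R_N}{R_{N'}}$ only if both $x$ and $y$ lie within distance $N+2$ of its current. There are $O(N^2)$ such terms, so by Lemma \ref{lem:prod}(i) their sum has seminorm $O(N)$. The Cauchy-Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:general}]
Let $N_k=2^kN_0$, with $N_0$ large and fixed, and put
\[
g=\frac1n\sum_{k=1}^n\frac{Y_{N_k}}{N_k}.
\]
By (A), both $\hat\jmath$ and $\delta g$ are orthogonal to the $M^\mu$ in $\mathcal H$. Proposition \ref{prop:cubic} then gives
\[
\nm{\hat\jmath-\delta g}\leq\frac Cn\Bigl(\sum_{k,k'=1}^n2^{-|k-k'|}\Bigr)^{1/2}+\frac Cn\sum_{k=1}^nN_k^{-1/2}\leq\frac{C}{\sqrt n}.
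\]
Since $\|Y_N\|=O(N^3)$, the bound \eqref{crude} gives $\nm g\leq C\,2^{3n}$. The observable $\hat\jmath$ is a nonzero multiple of some $j^\xi$, so by \eqref{varup}
\[
F(T)\leq C\Bigl(2^{6n}+\frac{T^2}{n}\Bigr).
\]
For large $T$, take $n=\lfloor\frac16\log_2T\rfloor$ and apply Lemma \ref{lem:var}.
\end{proof}

\section{Explicit models}\label{sec:models}

The hypotheses (A), (B) and (C) will now be verified for each model.

\subsection{Brickwork circuits}

A cell consists of two sites, with mean-zero spins $a_x$ and $b_x$, and $M_x=a_x+b_x$. The gate is a state-preserving automorphism $\Gamma$ of the observables on two sites, which commutes with the symmetry group. Let $\Gamma_1$ apply the gate to every pair $(a_x,b_x)$, and let $\Gamma_2$ apply it to every pair $(b_x,a_{x+1})$. One time step is $\Phi=\Gamma_1\Gamma_2$.

\begin{prop}\label{prop:circuit}
Suppose that $a'=\Gamma a$ and $b'=\Gamma b$ satisfy
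\begin{equation}\label{gatelaw}
a'+b'=a+b,\qquad a'\wedge b'-a\wedge b=\kappa(b'-a)^3,
\end{equation}
for some $\kappa\neq0$, where the upper index denotes the third component. Then $\delta M_x=j_{x-1}-j_x$ for a current with $\ip{M^\mu}{j^\nu}=0$, and (B) and (C) hold with $q=a\wedge b-\kappa a^3$.
\end{prop}

\begin{proof}
Let primes denote images under $\Gamma_1$, and double primes images under $\Phi$. The current is
\[
j_x=b_x'-b_x''=a''_{x+1}-a'_{x+1}.
\]
Applying \eqref{gatelaw} to the first and second layers respectively gives
\begin{align*}
\delta(a_0\wedge b_0)&=j_{-1}\wedge b_0'-a_0''\wedge j_0+\kappa(b_0'-a_0)^3,\\
j_0\wedge a_1'-b_0''\wedge j_0&=b_0'\wedge a_1'-b_0''\wedge a_1''=-\kappa(a_1''-b_0')^3 .
\end{align*}
Since $M_1=a_1'+b_1'$ and $\theta M_0=a_0''+b_0''$, these combine to give
\[
j_0\wedge M_1-\theta M_0\wedge j_0\equiv\delta(a_0\wedge b_0)-\kappa(a_0''-a_0)^3=\delta q .
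\]
This is (B). No factors have been commuted.

For the inner products, note that $q=a_0'\wedge b_0'-\kappa b_0'^3$, and apply $\Gamma_1^{-1}$. The current becomes $a-a'$, where $(a,b)$ now denotes the pair entering one gate of $\Gamma_2$, and $(a',b')$ its image. Terms which contain any other spin do not contribute. Thus
\[
\ip{M^\mu}{j^\nu}=\av{(a+b)^\mu a^\nu}-\av{(a'+b')^\mu a'^\nu}=0 .
\]
Since $a\wedge b-\kappa a^3=a'\wedge b'-\kappa b'^3$, also
\[
\gamma=\av{a^3(a\wedge b-\kappa a^3)}-\av{a'^3(a'\wedge b'-\kappa b'^3)}=-\kappa\|a^3\|^2\neq0 .\qedhere
\]
\end{proof}

\paragraph{Model (I).} The spins are uniformly distributed on $S^2$, the group is $SO(3)$, and $a\wedge b$ is the third component of $a\times b$. All that is required is given by Proposition \ref{prop:gate}.

\paragraph{Model (II).} The components of the spin form an orthonormal basis $t^\mu$ of the traceless Hermitian $n\times n$ matrices, and the group is $SU(n)$. Since $P=1/n+\sum_\mu t^\mu\otimes t^\mu$, the definition
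\begin{equation}\label{wedgeP}
a\wedge b=\ii[P,b^3]=\ii\Delta P,\qquad\Delta=a^3-b^3,
\end{equation}
has the required form, with $\Omega_{\mu\nu}=\ii\operatorname{tr}(t^3[t^\nu,t^\mu])$. Let $\Gamma A=e^{\ii\psi P}Ae^{-\ii\psi P}$ and $w=a\wedge b$. Because $\Delta$ anticommutes with $P$,
\[
\Gamma\Delta=\Delta\cos2\psi-w\sin2\psi,\qquad\Gamma w=w\cos2\psi+\Delta\sin2\psi .
\]
Hence $\Gamma w-w=(\Delta+\Gamma\Delta)\tan\psi=2(a-b')^3\tan\psi$. This is \eqref{gatelaw} with $\kappa=-2\tan\psi$. The quantum gate thus obeys the same two laws as the map obtained from the star-triangle relation.

\subsection{Hamiltonian chains}

A cell is now a single site. In both models $h$ commutes with $M_0+M_1$, so the current is
\[
j=\ii[h,M_1]=-\ii[h,M_0].
\]
Cyclicity of the trace gives $\ip{M^\mu}{j^\nu}=0$. By the Leibniz rule for $[h,\,\cdot\,]$, hypothesis (B) becomes
\begin{equation}\label{hamB}
\delta q\equiv-\ii[h,M_0\wedge M_1].
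\end{equation}

\paragraph{Model (III).} Take $h=P$ and $M^\mu=t^\mu$, with the product \eqref{wedgeP}. Then $M_0\wedge M_1=j^3$, and
\[
-\ii[P,M_0\wedge M_1]=[P,\Delta P]=2(M_1^3-M_0^3)\equiv0 .
\]
So \eqref{hamB} holds with $q=0$, and $\gamma=\|j^3\|^2>0$.

\paragraph{Model (IV).} Let $c_{x\uparrow},c_{x\downarrow}$ be fermions, with number operators $n_{x\uparrow},n_{x\downarrow}$. Put $A=c_{0\uparrow}^*c_{1\uparrow}$ and $B=c_{0\downarrow}^*c_{1\downarrow}$. The Hamiltonian density is $h=k+Uv$, where
\[
k=-(A+A^*+B+B^*),\qquad v=\bigl(n_{0\uparrow}-\tfrac12\bigr)\bigl(n_{0\downarrow}-\tfrac12\bigr).
\]
Only even observables occur below. The Jordan-Wigner transformation preserves their supports and traces, so the model has the form required in Section \ref{sec:bounds}. The spin is $M=\frac12c_0^*\bs c_0$, the group is $SU(2)$, and $\wedge$ is the third component of the vector product. Then
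\[
j^3=-\tfrac\ii2(A-A^*-B+B^*),\qquad M_0\wedge M_1=\tfrac\ii2(A^*B-AB^*).
\]
Write $\Delta_s=n_{0s}-n_{1s}$, so that $[A,A^*]=\Delta_\uparrow$ and $[B,B^*]=\Delta_\downarrow$. With $X=\Delta_\downarrow(A+A^*)-\Delta_\uparrow(B+B^*)$, direct calculation gives
\[
\ii[k,M_0\wedge M_1]=-\tfrac12X,\qquad\ii[v_0+v_1,j^3]=\tfrac12X .
\]
The observable $v$ commutes with the spins. Also $[\sum_xk_x,j^3]\equiv0$, because translation-invariant hopping operators for the same species commute. Hence \eqref{hamB} holds with $q=j^3/U$, in agreement with the Yangian generator of \cite{UK}.

The current changes the particle numbers on its two sites, whereas $M_0\wedge M_1$ does not. Therefore $\gamma=\|j^3\|^2/U\neq0$. This completes the proof of Theorem \ref{thm:main}.

\begin{remark}
The transformation $c_{x\downarrow}\mapsto(-1)^xc_{x\downarrow}^*$ changes the sign of $U$, and sends $M^3_x$ to $\frac12(n_{x\uparrow}+n_{x\downarrow}-1)$. Theorem \ref{thm:main} therefore also holds for charge transport in the Hubbard chain at infinite temperature and half filling.
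\end{remark}

\section{Summary}

The generating function built from the simplest classical star-triangle relation reproduces the gate of model (I) with its two conservation laws, and the second of these is a local form of a bilocal charge. This charge was shown to exclude both diffusive and ballistic spin transport at infinite temperature. The same argument applies to the classical circuit, its quantum counterparts, the Heisenberg chain and the Hubbard chain. In continuous time, $F(T)/T$ is the Green-Kubo integral $\int_0^\infty e^{-t/T}\ip{j^3}{j^3(t)}\,dt$, which therefore diverges at least as fast as $T^{1/5}$. The Drude weight $\lim_{t\to\infty}V(t)/t^2$ vanishes.

The conjectured law $V(t)\sim t^{4/3}$ remains open. The loss in the lower bound comes from the factor $F(\ell)/\ell^3$ in \eqref{closed}, where the current at distance $\ell$ is averaged only over times of order $\ell$. Beyond such times it is no longer independent of the spin at the origin. If that factor could be replaced by $F(T)/(\ell T^2)$, which corresponds to averaging up to time $T$, then \eqref{closed} would give the exponent $4/3$. Only the two leading coefficients of the Lax representation have been used here, and it is natural to expect that a matching upper bound will need the rest of the Yang-Baxter structure. The proofs also rely on the state being a product, so finite temperature needs separate treatment.

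\end{document}
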